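\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{situ}[thm]{Situation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\e}{\mathbf e}
\newcommand{\C}{\mathcal C}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}
\title[$C^0$ invariance of Lagrangian Floer theory]{$C^0$ invariance of the filtered $A_\infty$ algebra of a Lagrangian submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the filtered $A_\infty$ algebra of a spin Lagrangian submanifold of a closed symplectic manifold is invariant under symplectic homeomorphisms. It is also unchanged when the Lagrangian is replaced by any exact Lagrangian in a Weinstein neighborhood. No monotonicity, rationality or unobstructedness is assumed. Both results follow from a local-to-global theorem for Liouville subdomains, which we prove by a two-sided version of Fukaya's lemma on cyclic elements.
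\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a closed symplectic manifold. By a \emph{brane} we mean a closed connected embedded Lagrangian submanifold $L\subset X$ with an orientation and a spin structure. Fukaya, Oh, Ohta and Ono \cite{FOOO} associate to it a unital filtered $A_\infty$ algebra
\[
A(L)=\bigl(H^*(L;\Lambda_0),\{\m_k\}_{k\ge0}\bigr)
\]
over the Novikov ring $\Lambda_0$. It is curved in general, and its isomorphism class is invariant under symplectomorphisms. It determines whether $L$ is unobstructed, and it determines the potential function and the Floer cohomology of $L$.

A \emph{symplectic homeomorphism} $h:X\to X'$ is a homeomorphism which is a uniform limit of symplectomorphisms. Suppose that $h(L)$ is a smooth submanifold. Then it is Lagrangian \cite{LS,HLS}, and one asks which invariants it shares with $L$. Buhovsky and Opshtein \cite{BO} showed that the area homomorphism of a torus is preserved. Membrez and Opshtein \cite{MO} showed that the area homomorphism and the Maslov class are preserved in general. These are the classical invariants. This paper answers the question for $A(L)$, which records the holomorphic disks.

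A \emph{Weinstein neighborhood} of $L$ is a symplectically embedded closed disk bundle $U\cong D^*L$ with zero section $L$. It need not be small.

\begin{thm}\label{main}
Let $L\subset X$ be a brane.
\begin{enumerate}
\item Let $K$ be a closed connected Lagrangian submanifold which lies in the interior of a Weinstein neighborhood of $L$ and is exact there. Then $K$ has a brane structure for which there is an isomorphism $f:A(L)\to A(K)$ of unital filtered $A_\infty$ algebras.
\item One can choose $f$ so that, for every bounding cochain $b$ of $L$, the objects $(L,b)$ and $(K,f_*b)$ are isomorphic in the Fukaya category of $X$ over the Novikov field $\Lambda$.
\item Let $h:X\to X'$ be a symplectic homeomorphism such that $h(L)$ is a smooth submanifold. Then $h(L)$ has a brane structure for which $A(h(L))\cong A(L)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor1}
Let $L'$ be the brane $K$ of (1) or the brane $h(L)$ of (3). There is a bijection between the weak bounding cochains of $L$ and those of $L'$. It preserves the potential and the Floer cohomology over $\Lambda_0$, torsion included. In particular $L'$ is unobstructed if and only if $L$ is. If the Floer cohomology of $L$ over $\Lambda$ is nonzero for some weak bounding cochain, then $L'$ is not displaceable.
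\end{cor}

We deduce Theorem \ref{main} from the following statement, in which $U$ is not required to be a cotangent disk bundle.

\begin{thm}\label{local}
Let $(U,\theta)$ be a compact Liouville domain, symplectically embedded in $X$ with codimension zero. Let $L_0,L_1\subset\Int U$ be exact branes which are isomorphic in the $\Z_2$-graded exact Fukaya category of $U$ over $\R$. Then there is an isomorphism $f:A(L_0)\to A(L_1)$ between their algebras in $X$. For every bounding cochain $b$ of $L_0$, the objects $(L_0,b)$ and $(L_1,f_*b)$ are isomorphic in the Fukaya category of $X$ over $\Lambda$.
\end{thm}

There are two further consequences. The first concerns the Lagrangian $C^0$ flux conjecture of Atallah, Chass\'e, Leclercq and Shelukhin \cite{ACLS}, which asks whether Hamiltonian orbits of Lagrangians are closed in the Hausdorff topology. They prove it for circles, $2$-spheres, projective planes and rational $2$-tori. We obtain a Floer theoretic version for uniform convergence and for every spin diffeomorphism type.

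\begin{cor}\label{cor2}
Let $N\subset X$ be a closed connected Lagrangian submanifold such that $\omega(H_2(X,N;\Z))$ is discrete. Let $\varphi_k$ be symplectomorphisms of $X$ such that $\varphi_k|_N$ converges uniformly to a homeomorphism onto a brane $L$. Then $A(N)\cong A(L)$ for some brane structure on $N$.
\end{cor}

The second concerns $C^0$ symplectic mapping classes, which Jannaud \cite{Ja} detected in Liouville domains by barcodes. See also \cite[Section 8.6]{KSW}. Write $\mathcal O(L)$ for the set of isomorphism classes of objects of the Fukaya category supported on $L$, for all brane structures and all bounding cochains.

\begin{cor}\label{cor3}
Let $L$ be a brane with $H^1(L;\R)=0$. The map $\varphi\mapsto\mathcal O(\varphi(L))$ on symplectomorphisms of $X$ extends to a locally constant map on the group of symplectic homeomorphisms. Hence a symplectomorphism with $\mathcal O(\varphi(L))\ne\mathcal O(L)$ is not in the identity component of that group.
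\end{cor}

We now describe what was known. Theorem \ref{main} (1) and (2) follow from Hamiltonian invariance whenever the nearby Lagrangian conjecture holds for $L$. This covers $S^1$, $S^2$ and $T^2$; see the references in \cite{ACLS}. A counterexample to that conjecture in high dimension has recently been announced \cite{OA}, so this route is not available in general. We do not use \cite{OA}. Inside $T^*L$, the isomorphism between $K$ and $L$ is due to Fukaya--Seidel--Smith, Nadler, Abouzaid and Kragh \cite{FSS,Na,Ab,Kr}, and we do use it.

The closest result to Theorem \ref{local} is that of Pascaleff and Tonkonog \cite{PT}. They deduce the equality of the potentials of two \emph{monotone} Lagrangians from their Floer theory in a Liouville subdomain. The idea of regarding the ambient theory as a deformation of an exact one goes back to Seidel \cite{Se1}. A recent local-to-global framework, for weakly tautologically unobstructed Lagrangians, is \cite{AGV}. As far as we know, Theorems \ref{main} and \ref{local} were open for general Lagrangians, and so was their consequence for unobstructedness.

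Our method comes from Fukaya's paper \cite{Fu1} on the Atiyah--Floer conjecture. Proposition 3.5 there says that a filtered $A_\infty$ module with a cyclic element determines a bounding cochain, namely the one which makes that element a cycle. The natural module in our problem is the Floer complex of $L_0$ and $L_1$. It has no cyclic element, because every holomorphic strip between distinct intersection points has positive area. We repair this in two steps. We first contract both Lagrangians by the Liouville flow, until all their action differences are smaller than the area of any curve which leaves $U$. We then rescale each generator by its action. The result is a new $\Lambda_0$ lattice, whose reduction modulo the maximal ideal is the exact Floer complex in $U$. The local isomorphism is a cyclic element on both sides of its canonical model. Section \ref{sec:cyclic} shows that such an element identifies the two curved algebras, even when neither has a bounding cochain.

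The virtual fundamental chain constructions of \cite{FOOO,Fu2} are used as a black box. Section \ref{sec:review} states what we take from them.

\section{Lagrangian Floer theory: review}\label{sec:review}

Let $\Lambda_0$ be the ring of series $\sum a_iT^{\lambda_i}$ with $a_i\in\R$, $\lambda_i\ge0$ and $\lambda_i\to\infty$. Let $\Lambda_+$ be its maximal ideal and $\Lambda$ its field of fractions. Our modules are $\Z_2$-graded and have the form $C=\overline C\,\widehat\otimes\,\Lambda_0$. Structure maps are \emph{gapped}. This means that they are sums $\sum_{\lambda\in G}T^\lambda\varphi_\lambda$, where $G\subset\R_{\ge0}$ is a discrete submonoid and the $\varphi_\lambda$ are defined over $\R$. We call $\varphi_0$ the \emph{reduction}.

Let $BA$ be the completion of $\bigoplus_{k\ge0}A[1]^{\otimes k}$, with the deconcatenation coproduct $\Delta$. Signs follow the Koszul rule for the shifted degrees.

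A \emph{filtered $A_\infty$ algebra} is given by an odd map $\m:BA\to A[1]$ whose coderivation $\hat d$ satisfies $\m\hat d=0$. Its component of arity $k$ and energy $\lambda$ is written $\m_{k,\lambda}$, and we require $\m_{0,0}=0$. A \emph{bimodule} over $(A,A')$ is given by an odd map $\n:BA\otimes D[1]\otimes BA'\to D[1]$ with $\n\hat d_D=0$, where
\begin{equation}\label{dD}
\hat d_D=\hat d\otimes1\otimes1+(1\otimes\n\otimes1)(\Delta\otimes1\otimes\Delta)+1\otimes1\otimes\hat d'.
\end{equation}
Its components are $\n_{k,l,\lambda}$. Algebras and bimodules are strictly unital. For a bimodule this means
\[
\n_{1,0,0}(\e,y)=(-1)^{\deg y}\n_{0,1,0}(y,\e')=y,
\]
and that every other component vanishes when a unit is inserted.

An even map $f:BA\to A'[1]$ with $f_{0,0}=0$ induces a coalgebra map $\hat f:BA\to BA'$. It is a \emph{homomorphism} if $\m'\hat f=f\hat d$. It is \emph{unital} if $f_{1,0}(\e)=\e'$ and all other components vanish on words containing $\e$. A unital homomorphism with $f_{1,0}$ bijective has a unital inverse, found by induction on arity and energy. This is what we mean by an isomorphism.

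For an odd element $b\equiv0\bmod T^c$, with $c>0$, put $e^b=\sum_kb^{\otimes k}$. We call $b$ a \emph{weak bounding cochain} if $\m(e^b)=W(b)\e$ for a scalar $W(b)$, the \emph{potential}. It is a \emph{bounding cochain} if $W(b)=0$. Inserting $b$ in all possible places gives the twisted operations, and in particular the Floer differential. An isomorphism $f$ induces a bijection $f_*b=f(e^b)$ of weak bounding cochains. It preserves $W$ and identifies the twisted complexes.

The geometric input is the following. See \cite[Theorems A, F and G]{FOOO} for algebras and bimodules, and \cite[Sections 3, 14 and 15]{Fu2} for the category in the de Rham model.

\begin{thm}[Fukaya--Oh--Ohta--Ono, Fukaya]\label{input}
Let $J$ be a compatible almost complex structure on $X$, and let $\mathbb L$ be a finite set of pairwise transversal branes. There is a gapped, unital, curved filtered $A_\infty$ category $\C$ with set of objects $\mathbb L$ and with the following properties.
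\begin{enumerate}
\item $\C(L,L)=\Omega(L)\widehat\otimes\Lambda_0$, and its reduction is the de Rham algebra. For $L\ne L'$ the module $\C(L,L')$ is free on $L\cap L'$. An input or output of this second kind is called a corner.
\item The coefficient of $T^E$ in an operation with prescribed corners vanishes unless there is a stable $J$-holomorphic polygon of area $E$ with those corners.
\item Up to isomorphism, the canonical model $A(L)$ of $\C(L,L)$ is independent of the choices and invariant under symplectomorphisms. The same holds for the relation of isomorphism, over $\Lambda$, between objects $(L,b)$. For a Hamiltonian diffeomorphism $\varphi$, the objects $(L,b)$ and $(\varphi(L),\varphi_*b)$ are isomorphic over $\Lambda$.
\end{enumerate}
\end{thm}

We also use the standard fact that this construction extends the exact theory, in the following form.

\begin{rem}[Comparison with the exact theory]\label{compare}
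Let $L_0,L_1\in\mathbb L$ be exact in the interior of a Liouville domain $U\subset X$. Extend $J|_U$ to a compatible structure on the completion $\widehat U$ which is convex at infinity. Consider stable polygons with boundary on $L_0\cup L_1$ and at most two corners. Suppose that for some $\delta>0$:
\begin{enumerate}
\item[(a)] those in $X$ of area less than $\delta$ lie in $\Int U$;
\item[(b)] those in $\widehat U$ all lie in $\Int U$ and have area less than $\delta$.
\end{enumerate}
Then the terms of $\m_1$ and $\m_2$ of energy less than $\delta$, taken with $T=1$, compute the Floer cohomology groups and products of $L_0,L_1$ in the exact Fukaya category of $U$.

Indeed, by (a) and (b) these terms are defined by the same moduli spaces as the construction of Theorem \ref{input} in $\widehat U$. The result on cohomology is independent of the perturbation and of the almost complex structure, which may vary across the strip \cite[Sections 3.7 and 5.3]{FOOO}. There is no bubbling in $\widehat U$, so a generic such structure is regular and needs no virtual perturbation. One then has Floer's complex with its usual products, where $HF(L_i,L_i)$ is identified with $H^*(L_i)$ as in \cite{Se2}. This is the only place where two models of Floer theory are compared.
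\end{rem}

\section{Two-sided cyclic elements}\label{sec:cyclic}

This section is algebraic. Let $A$ and $A'$ be filtered $A_\infty$ algebras, and let $D$ be a bimodule over them. We take one monoid $G$ for all three.

\begin{defn}
An even element $x\in\overline D$ is a \emph{two-sided cyclic element} if $\n_{0,0,0}(x)=0$ and the maps
\[
\ell:\overline A\to\overline D,\quad \ell(a)=\n_{1,0,0}(a,x),
\qquad
r:\overline{A'}\to\overline D,\quad r(a')=\n_{0,1,0}(x,a')
\]
are both bijective.
\end{defn}

We regard $x$ as an odd map $\Lambda_0\to D[1]$. For an even map $f:BA\to A'[1]$ with $f_{0,0}=0$, put
\[
\Phi_f=(1\otimes x\otimes\hat f)\Delta:\ BA\longrightarrow BA\otimes D[1]\otimes BA'.
\]

\begin{prop}\label{cyclic}
Let $x$ be a two-sided cyclic element. There is a unique $G$-gapped $f$ with $f_{0,0}=0$ and
\begin{equation}\label{eq}
\n\,\Phi_f=0.
\end{equation}
It is an isomorphism $A\to A'$. For every weak bounding cochain $b$ of $A$ we have
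\begin{equation}\label{closed}
\n(e^b\otimes x\otimes e^{f_*b})=0.
\end{equation}
\end{prop}

The proof follows that of \cite[Proposition 3.5]{Fu1}, which treats a one-sided module and produces the single component $f_0$. Cyclic elements on both sides also occur in the work of Lau, Leung and Li \cite{LLL} on Lagrangian correspondences. Without curvature, the passage from a bimodule to a homomorphism is a standard form of the Yoneda lemma.

\begin{proof}
Say that $(k',\lambda')$ \emph{precedes} $(k,\lambda)$ if $k'\le k$, $\lambda'\le\lambda$ and the two pairs differ. Each element of $\Z_{\ge0}\times G$ has finitely many predecessors.

\emph{Step 1: solving \eqref{eq}.} The component $(0,0)$ of \eqref{eq} is the hypothesis $\n_{0,0,0}(x)=0$. Let $(k,\lambda)\ne(0,0)$, and evaluate the coefficient of $T^\lambda$ on a word $\mathbf a$ of length $k$. This is a finite sum, because $f_{0,0}=0$. A term containing $f_{k,\lambda}$ has no letters and no energy left for its other factors. So the equation reads
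\begin{equation}\label{rec}
r\bigl(f_{k,\lambda}(\mathbf a)\bigr)+(\text{terms in which only preceding components of $f$ occur})=0.
\end{equation}
Since $r$ is bijective, this determines $f$ uniquely by induction. The solution is even, because $\n\Phi_f$ and $r$ are even for the shifted degrees.

\emph{Step 2: $f$ is a homomorphism.} Put $\rho=\m'\hat f-f\hat d$. The map $\hat\rho=\hat d'\hat f-\hat f\hat d$ is a coderivation along $\hat f$. Hence
\[
\hat\rho=(\hat f\otimes\rho\otimes\hat f)(\Delta\otimes1)\Delta.
\]
Apply \eqref{dD} to $\Phi_f$. The middle term gives $(1\otimes\n\Phi_f\otimes\hat f)(\Delta\otimes1)\Delta$, which is zero by \eqref{eq}. Since $x$ is odd, we obtain
\begin{align*}
\hat d_D\Phi_f&=(\hat d\otimes x\otimes\hat f-1\otimes x\otimes\hat d'\hat f)\Delta,\\
\Phi_f\hat d&=(-\hat d\otimes x\otimes\hat f+1\otimes x\otimes\hat f\hat d)\Delta.
\end{align*}
Add these equations and apply $\n$. Since $\n\hat d_D=0$ and $\n\Phi_f=0$, we find
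\begin{equation}\label{defect}
\n\,(1\otimes x\otimes\hat\rho)\Delta=0.
\end{equation}
Suppose that all components of $\rho$ preceding $(k,\lambda)$ vanish. Then the component $(k,\lambda)$ of \eqref{defect} is $r\circ\rho_{k,\lambda}=0$. So $\rho_{k,\lambda}=0$, and by induction $\rho=0$.

\emph{Step 3: the leading term.} For $(k,\lambda)=(1,0)$, equation \eqref{rec} is
\[
r(f_{1,0}(a))=(-1)^{\deg a}\ell(a).
\]
Thus $f_{1,0}$ is bijective. As $\ell(\e)=x=r(\e')$, we also have $f_{1,0}(\e)=\e'$.

\emph{Step 4: $f$ is unital.} Let $(k,\lambda)\ne(1,0)$, and let $\mathbf a$ contain the letter $\e$. We prove $f_{k,\lambda}(\mathbf a)=0$ by induction. Consider a term of \eqref{rec} other than the first. The letter $\e$ is either an input of $\n$ or an input of a preceding component of $f$. In the second case that component returns $0$ or $\e'$. So, if the term is nonzero, $\n$ has a unit among its inputs. This unit must then be its only input besides $x$, and the energy must be zero. That forces $(k,\lambda)=(1,0)$, which we excluded. Hence $r(f_{k,\lambda}(\mathbf a))=0$, as required.

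Finally, $\Delta e^b=e^b\otimes e^b$ and $\hat f(e^b)=e^{f_*b}$. Evaluating \eqref{eq} on $e^b$ gives \eqref{closed}.
\end{proof}

In our application the maps $\ell$ and $r$ are bijective only on cohomology. Let $i:A_{\rm can}\to A$ and $i':A'_{\rm can}\to A'$ be unital canonical models \cite[Section 5.4]{FOOO}.

\begin{cor}\label{homological}
Let $\bar x\in\overline D$ be an even cycle. Suppose that multiplication by $\bar x$ induces bijections
\[
H(\overline A)\longrightarrow H(\overline D)\longleftarrow H(\overline{A'}).
\]
Then there is an isomorphism $f:A_{\rm can}\to A'_{\rm can}$ with the following property. For every bounding cochain $b$ of $A_{\rm can}$ there is an even element $x_b\in D$ which is closed for the differential twisted by $i_*b$ and $i'_*f_*b$, and whose reduction is cohomologous to $\bar x$.
\end{cor}

\begin{proof}
Pull $D$ back along $i$ and $i'$. The result is a unital bimodule over the canonical models. Choose a contraction of $\overline D$ onto its cohomology, with inclusion $j$, projection $p$ and homotopy $\eta$ satisfying $\eta^2=p\eta=\eta j=0$. Homotopy transfer \cite[Section 5.4]{FOOO} gives a bimodule structure on $D_{\rm can}=H(\overline D)\widehat\otimes\Lambda_0$. It also gives a bimodule homomorphism $\iota:D_{\rm can}\to D$ with leading term $j$.

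The transferred operations are compositions of operations of $D$ separated by $\eta$, with $j$ at the start and $p$ at the end. A unit can enter such a composition only through an operation equal to $\pm\mathrm{id}$. If another operation is present, this produces one of $\eta^2$, $p\eta$, $\eta j$. Therefore $D_{\rm can}$ is unital.

The differential of $D_{\rm can}$ has zero reduction, and the reductions of its two binary operations are the products induced on cohomology. So $x=[\bar x]$ is a two-sided cyclic element, and Proposition \ref{cyclic} gives $f$. Put $x_b=\iota(e^b\otimes x\otimes e^{f_*b})$. The map $y\mapsto\iota(e^b\otimes y\otimes e^{f_*b})$ is a chain map between the twisted complexes, with reduction $j$. Hence $x_b$ is closed by \eqref{closed}, and its reduction is $j[\bar x]$.
\end{proof}

\section{From a Liouville domain to the ambient manifold}\label{sec:local}

In this section we prove Theorem \ref{local}. Fix a compatible almost complex structure $J$ on $X$, and extend $J|_U$ to $\widehat U$ as in Remark \ref{compare}. Let $\zeta^s$ be the Liouville flow on $\widehat U$, and put $U_1=\zeta^{-1}(U)$.

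\begin{lem}\label{gap}
There is $\delta>0$, depending only on $U$ and $J$, with the following property. A stable holomorphic polygon in $X$ or in $\widehat U$, whose boundary lies in $U_1$ and which is not contained in $\Int U$, has area at least $\delta$.
\end{lem}

\begin{proof}
Let $S=\zeta^{-1/2}(\partial U)$. Choose $r_0>0$ so that the closed ball of radius $r_0$ about any point of $S$ lies in $\Int U\setminus U_1$. The image of the polygon is connected, so a nonconstant component passes through a point of $S$. The ball of radius $r_0$ about that point does not meet the boundary of the polygon. The monotonicity lemma \cite[Proposition 4.3.1]{Si} bounds the area inside the ball from below by a constant depending only on $r_0$ and $J|_U$.
\end{proof}

The point is that $\delta$ does not depend on the Lagrangians. We now move them.

After a small Hamiltonian isotopy in $\Int U$ we may assume that $L_0$ and $L_1$ are transversal. Write $\theta|_{L_i}=dg_i$. For $s\ge0$ the Lagrangian $\zeta^{-s}(L_i)$ is exact, with primitive $e^{-s}g_i\circ\zeta^s$. An isotopy of closed exact Lagrangians in $\Int U$ is generated by a Hamiltonian with compact support in $\Int U$. So $\zeta^{-s}(L_i)$ is Hamiltonian isotopic to $L_i$, both in $U$ and in $X$.

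By Theorem \ref{input} (3), it is enough to prove Theorem \ref{local} for the pair $\zeta^{-s}(L_0)$, $\zeta^{-s}(L_1)$. This pair is still transversal and still isomorphic in $U$. Taking $s$ large, we arrive at the following.

\begin{situ}\label{sit}
The branes $L_0,L_1$ are transversal, lie in $U_1$, and are isomorphic in the exact Fukaya category of $U$. Their primitives satisfy
\[
\epsilon:=2\max_{p\in L_0\cap L_1}|g_0(p)-g_1(p)|<\delta.
\]
\end{situ}

Let $\C$ be the category of Theorem \ref{input} for $\mathbb L=\{L_0,L_1\}$. Give a generator $p$ of $\C(L_0,L_1)$ the action $\pm(g_0(p)-g_1(p))$. Give the same point, as a generator of $\C(L_1,L_0)$, the opposite action. Give differential forms the action $0$. By Stokes' theorem, one choice of the sign makes the area of every polygon in $\widehat U$ equal to
\begin{equation}\label{stokes}
\sigma=(\text{sum of the actions of the inputs})-(\text{action of the output}).
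\end{equation}
We fix this choice and write $\mathfrak a(p)$ for the action. When there are at most two corners, $|\sigma|\le\epsilon<\delta$. Together with Lemma \ref{gap}, this shows that hypotheses (a) and (b) of Remark \ref{compare} hold.

\begin{defn}
For $i\ne j$ let $D_{ij}\subset\C(L_i,L_j)\otimes\Lambda$ be the $\Lambda_0$ lattice with basis
\[
T^{-\mathfrak a(p)}p,\qquad p\in L_0\cap L_1.
\]
Put $D_{ii}=\C(L_i,L_i)$.
\end{defn}

\begin{lem}\label{lattice}
The operations of $\C$ with at most two corners preserve the lattices $D_{ij}$ and are gapped in the new bases. Their reductions are the sums of their terms of energy less than $\delta$, taken with $T=1$.
\end{lem}

\begin{proof}
A term with exponent $E$ in the old bases has exponent $E-\sigma$ in the new ones, with $\sigma$ as in \eqref{stokes}. Suppose that the term is nonzero and $E<\delta$. By Theorem \ref{input} (2) and Lemma \ref{gap}, there is a polygon of area $E$ in $U$ with the given corners. Hence $E-\sigma=0$. If instead $E\ge\delta$, then $E-\sigma\ge\delta-\epsilon>0$.

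Only finitely many values of $\sigma$ occur. So only finitely many new exponents lie below any given bound, and they generate a discrete monoid.
\end{proof}

\begin{rem}
Operations with many corners need not preserve these lattices, because $\sigma$ grows with the number of corners. We never apply such an operation to them. Inserting bounding cochains adds no corners.
\end{rem}

\begin{proof}[Proof of Theorem \ref{local}]
By Lemma \ref{lattice}, $D_{01}$ is a unital gapped bimodule over $D_{00}$ and $D_{11}$. By the same lemma and Remark \ref{compare}, the groups $H(\overline D_{ij})$, with the products induced by $\m_2$, are the morphism groups and compositions of the exact Fukaya category of $U$. Let $\bar x\in\overline D_{01}$ be an even cycle representing an isomorphism in that category. Composition with an isomorphism is bijective, so $\bar x$ satisfies the hypothesis of Corollary \ref{homological}. We obtain an isomorphism
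\[
f:A(L_0)\longrightarrow A(L_1).
\]

Now let $b$ be a bounding cochain of $A(L_0)$. Twist $\C$ by the bounding cochains $i_*b$ on $L_0$ and $i'_*f_*b$ on $L_1$, and denote the twisted operations by $\m^b_k$. Corollary \ref{homological} gives an even element $x_b\in D_{01}$ with $\m_1^b(x_b)=0$. For $j=0,1$ consider
\begin{equation}\label{yoneda}
D_{j0}\longrightarrow D_{j1},\qquad z\longmapsto\m^b_2(z,x_b).
\end{equation}
Only operations with two corners occur here, so this map is defined on the lattices. Up to the usual sign it is a chain map. Its reduction induces composition with $[\bar x]$ in the exact category, so that reduction is a quasi-isomorphism.

It follows that \eqref{yoneda} is a quasi-isomorphism. To see this, let $d$ be the differential of its cone. Then $d\equiv\bar d\bmod T^c$ for some $c>0$, and $\bar d$ has a contracting homotopy $\eta$ over $\R$. The chain map $d\eta+\eta d$ is congruent to the identity modulo $T^c$, so it is invertible by completeness. It is also null-homotopic. Hence the cone is acyclic.

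Tensor with $\Lambda$ and pass to cohomology. Surjectivity of \eqref{yoneda} for $j=1$ gives a class $y$ with $y\cdot x_b=\e_{L_1}$. Then
\[
(x_b\cdot y)\cdot x_b=x_b=\e_{L_0}\cdot x_b.
\]
Injectivity for $j=0$ gives $x_b\cdot y=\e_{L_0}$. Thus $x_b$ is an isomorphism from $(L_0,b)$ to $(L_1,f_*b)$.
\end{proof}

\section{Nearby Lagrangians and uniform limits}\label{sec:limits}

We need two results about cotangent bundles. Let $\pi:T^*L\to L$ be the projection and $\theta$ the tautological form.

\begin{thm}[{\cite{FSS,Na,Ab,Kr}; see also \cite{AK}}]\label{nearby}
Let $L$ be a closed connected oriented spin manifold, and let $K\subset T^*L$ be a closed connected exact Lagrangian submanifold. Then $\pi|_K$ is a homotopy equivalence. Moreover $K$ has a brane structure with which it is isomorphic to the zero section in the exact Fukaya category.
\end{thm}

This is usually stated with a shift and a rank one local system over $\Z$. In the $\Z_2$-graded category the shift is absorbed in the orientation of $K$. The local system has holonomy $\pm1$ and is absorbed in the spin structure.

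The second result was conjectured in \cite{BO}. It is proved in \cite{ACLS}, using an estimate which is essentially contained in \cite{MO}.

\begin{thm}[\cite{ACLS}]\label{flux}
Let $N$ and $L$ be closed manifolds. Let $j_k:N\to T^*L$ be Lagrangian embeddings which converge uniformly to a homeomorphism onto the zero section. Then $[j_k^*\theta]\to0$ in $H^1(N;\R)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} (1) and (2)]
A Weinstein neighborhood is a Liouville domain with completion $T^*L$. By Theorem \ref{nearby}, Theorem \ref{local} applies with $L_0=L$ and $L_1=K$.
\end{proof}

We turn to limits. Fix a Weinstein neighborhood $U$ of a brane $L\subset X$. Let $j_k:N\to X$ be Lagrangian embeddings which converge uniformly to a homeomorphism $j:N\to L$, and put $K_k=j_k(N)$. For large $k$ the map $j_k$ takes values in $\Int U$ and is homotopic to $j$ there. So the inclusion $K_k\subset U$ is a homotopy equivalence, and we have identifications
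\[
H_2(X,K_k;\Z)\cong H_2(X,U;\Z)\cong H_2(X,L;\Z).
\]
Let $\omega_k$ and $\omega_L$ be the area homomorphisms of $K_k$ and $L$, regarded as functions on the last group.

\begin{prop}\label{limit}
We have $\omega_k\to\omega_L$. If the sequence $\omega_k$ is eventually constant, then for all large $k$ there is a brane structure on $K_k$ with $A(K_k)\cong A(L)$.
\end{prop}

\begin{proof}
Define $\alpha_k\in H^1(L;\R)$ by $[\theta|_{K_k}]=(\pi|_{K_k})^*\alpha_k$. Then $j^*\alpha_k=[j_k^*\theta]$, so $\alpha_k\to0$ by Theorem \ref{flux}. Since $\theta$ vanishes on $L$, Stokes' theorem gives
\[
\omega_k(\beta)=\omega_L(\beta)+\langle\alpha_k,\partial\beta\rangle,\qquad\beta\in H_2(X,L;\Z).
\]
This proves the first assertion.

Suppose that $\omega_k$ is eventually constant. Then $\omega_k=\omega_L$ for large $k$, so $\alpha_k$ vanishes on the image of $\partial$. By the cohomology sequence of the pair $(X,L)$, the class $\alpha_k$ lies in the image $V$ of $H^1(X;\R)\to H^1(L;\R)$. Choose a linear map which assigns to each element of $V$ a closed one-form on $X$ restricting to that class. Applying it to $-\alpha_k$, we get closed one-forms $\xi_k$ on $X$ with $[\xi_k|_L]=-\alpha_k$ and $\xi_k\to0$ in the $C^\infty$ topology.

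Let $\psi_k^t$ be the flow of the vector field $Y_k$ defined by $\iota_{Y_k}\omega=\xi_k$. It consists of symplectomorphisms. For large $k$ we have $\psi_k^t(K_k)\subset\Int U$ for all $t\in[0,1]$. Cartan's formula gives
\[
[(\psi_k^1\circ j_k)^*\theta]=[j_k^*\theta]+[j_k^*\xi_k]=j^*\alpha_k-j^*\alpha_k=0.
\]
So $\psi_k^1(K_k)$ is exact in $U$. By Theorem \ref{main} (1), it has a brane structure for which its algebra is isomorphic to $A(L)$. Transport this structure to $K_k$ by $\psi_k^1$ and apply Theorem \ref{input} (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (3)]
Let $\varphi_k:X\to X'$ be symplectomorphisms converging uniformly to $h$. The submanifold $N=h(L)$ is Lagrangian by \cite{HLS}. Since $X$ is compact and $h$ is a homeomorphism, $\varphi_k^{-1}$ converges uniformly to $h^{-1}$. Put $j_k=\varphi_k^{-1}|_N$.

For large $k$ the maps of pairs $\varphi_k^{-1}:(X',N)\to(X,U)$ are all homotopic to $h^{-1}$, along short geodesics. They therefore induce one and the same isomorphism $H_2(X',N;\Z)\cong H_2(X,U;\Z)$. Under it, $\omega_k$ is the area homomorphism of $N\subset X'$. So $\omega_k$ is eventually constant. Proposition \ref{limit} and Theorem \ref{input} (3) now give
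\[
A(N)\cong A(\varphi_k^{-1}(N))\cong A(L).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
An isomorphism of unital filtered $A_\infty$ algebras identifies weak bounding cochains, potentials and twisted complexes. Nonzero Floer cohomology over $\Lambda$ excludes displacement \cite[Theorem G]{FOOO}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Put $j_k=\varphi_k|_N$. All the homomorphisms $\omega_k$ take values in the discrete group $\omega(H_2(X,N;\Z))$. They converge, and their domain is finitely generated. Hence they are eventually constant. Apply Proposition \ref{limit} and Theorem \ref{input} (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Let $\mathcal V$ be the set of homeomorphisms $\psi$ of $X$ such that $\psi(L)$ and $\psi^{-1}(L)$ lie in $\Int U$. It is a neighborhood of the identity. If $\psi\in\mathcal V$ is a symplectomorphism, then $\psi^{\pm1}(L)$ is exact in $U$, because its first real cohomology vanishes. Theorem \ref{main} (2), applied to each brane structure on $L$, gives
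\[
\mathcal O(L)\subset\mathcal O(\psi(L)),\qquad\mathcal O(L)\subset\mathcal O(\psi^{-1}(L)).
\]
Applying $\psi$ to the second inclusion shows that the first is an equality.

Consequently $\mathcal O(\varphi'(L))=\mathcal O(\varphi(L))$ for any symplectomorphisms $\varphi,\varphi'$ with $\varphi^{-1}\varphi'\in\mathcal V$. Every symplectic homeomorphism $h$ has an open neighborhood $\mathcal W$ with $\mathcal W^{-1}\mathcal W\subset\mathcal V$. Assign to $h$ the common value of $\mathcal O(\varphi(L))$ over the symplectomorphisms $\varphi\in\mathcal W$. This is the required locally constant extension.
\end{proof}

\section{Concluding remarks}

\subsection{The role of exactness}
Exactness cannot be dropped from Theorem \ref{main} (1). Every neighborhood of $L$ contains small displaceable tori, even when $L$ has nonzero Floer cohomology. The proof uses exactness twice. It makes the Liouville contraction a Hamiltonian isotopy, and it makes the area of a polygon in $U$ depend only on its corners.

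Corollary \ref{cor2} assumes uniform convergence of the embeddings, which makes $K_k\subset U$ a homotopy equivalence. For Hausdorff convergence one would first have to prove exactness in $U$. For rational Lagrangians this is reduced in \cite{ACLS} to a conjecture of Viterbo type, which we do not address.

\subsection{What the isomorphism does not give}
We do not claim that $K$ or $h(L)$ is Hamiltonian isotopic to $L$. On the contrary, Theorem \ref{main} says that an exact Lagrangian in $T^*L$ which is not Hamiltonian isotopic to the zero section cannot be distinguished from it by the algebra $A$, or as an object of the Fukaya category, after any symplectic embedding of a disk bundle containing it into a closed manifold. This statement concerns Floer theory with real coefficients. It says nothing about Floer homotopy types. We also do not claim that the isomorphism $f$ is independent of the choices made in its construction.

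\end{document}
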